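# The Peskin problem without the well-stretched condition: well-posedness and non-uniqueness by conformal welding

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the two-dimensional Peskin problem locally in time for every Hölder continuous parametrization of a $C^{1,\gamma}$ Jordan curve. Such data are supercritical: the stretching may vanish or be unbounded, and the energy may be infinite. The solution is unique if the parametrization is quasisymmetric. Uniqueness can fail for a $C^\infty$ injective parametrization whose derivative vanishes at one point. We also prove existence and uniqueness for arbitrary bi-Lipschitz parametrizations of $C^1$ curves, and a blow-up criterion involving only the shape of the string.

## 1. Introduction

The Peskin problem describes a closed Hookean string $X(\cdot,t):\mathbb T\to\mathbb C$, where $\mathbb T=\mathbb R/2\pi\mathbb Z$, moving with the Stokes flow generated by the force $X_{ss}$. After dividing time by $4$, the equation is (see [TW])

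$$X_t(s)=\frac1\pi\,\mathrm{p.v.}\!\int_{\mathbb T}\operatorname{Re}\Big[\frac{X_s(s')^2}{(X(s')-X(s))^2}\Big]\,(X(s')-X(s))\,ds'. \tag{P}$$

The space $W^{1,\infty}$ is scaling critical, and the energy space $H^1$ is supercritical. A string is *well stretched* if
$$|X|_*:=\inf_{s\ne s'}\frac{|X(s)-X(s')|}{\operatorname{dist}_{\mathbb T}(s,s')}>0 .$$

### Previous results

- Lin and Tong [LT] proved local well-posedness for well-stretched data in $H^{5/2}$. Mori, Rodenberg and Spirn [MRS] proved it in the little Hölder space $h^{1,\gamma}$.
- Critical spaces were reached by García-Juárez, Mori and Strain [GMS], Cameron and Strain [CS], Chen and Nguyen [CN], García-Juárez and Haziot [GH], and Chen, Hu and Nguyen [CHN]. The widest class, that of [CN], consists of well-stretched data close to a smooth map in $\dot B^1_{\infty,\infty}$.
- Tong and Wei [TW] proved global existence and convergence in $H^2$ to an equilibrium for well-stretched $h^{1,\gamma}$ data whose image $\Gamma$ satisfies
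$$\Phi_*(\Gamma):=\sup_{s\neq s'}\Big|\arg\frac{X_s(s)X_s(s')}{(X(s)-X(s'))^2}\Big|<\frac\pi4 .$$
They left open whether the assumptions on the stretching $|X_s|$ can be weakened.
- For straight or exactly circular strings, existence is known in the energy class [T, TW]. For the corresponding scalar problem, Tong [T] proved uniqueness when the logarithm of the stretching lies in $L^\infty\cap H^{1/2}$.

For a non-circular closed string, none of these results allows the stretching to vanish or to have a large jump.

### New results

Write $[\cdot]_\alpha$ for the Hölder seminorm over a period. Let $\mathcal Y(\gamma,M)$ be the set of $Y:\mathbb T\to\mathbb C$ with $\|Y_x\|_{C^\gamma}\le M$ and $|Y|_*\ge 1/M$. For a Jordan curve $\Gamma$, let $\|\Gamma\|_\gamma$ be the least $M$ such that its constant-speed parametrization lies in $\mathcal Y(\gamma,M)$.

A *circle map* is a continuous nondecreasing $\theta:\mathbb R\to\mathbb R$ with $\theta(s+2\pi)=\theta(s)+2\pi$. It is *quasisymmetric* if the images of adjacent intervals of equal length have uniformly comparable lengths. Quasisymmetric maps are Hölder continuous. They include all bi-Lipschitz circle maps, maps behaving like $|s|^a\operatorname{sgn}s$ for any $a>0$, and some maps with $\theta'=0$ almost everywhere.

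A solution is *regular* on an interval $I$ if it lies in $C^1(I;C^n)$ for all $n$ and $|X(t)|_*>0$ for $t\in I$. A *solution with datum $X_0$* is a regular solution on $(0,T]$ that converges uniformly to $X_0$ as $t\to0$. Put $\Gamma(t)=X(\mathbb T,t)$. We call the solution *tame* if, for some $\alpha,\beta\in(0,1)$,
$$\sup_{0<t\le T}\big([X(t)]_\alpha+\|\Gamma(t)\|_\beta\big)<\infty .$$

**Theorem 1.** *Let $\alpha,\gamma\in(0,1)$. Let $X_0=Y_0\circ\theta_0$, where $Y_0\in\mathcal Y(\gamma,M)$ and $\theta_0$ is a circle map with $[\theta_0]_\alpha\le M$.*

*(a) There is a tame solution with datum $X_0$ on $(0,T]$, where $T=T(\alpha,\gamma,M)>0$. If $X_0\in H^1$, it lies in $C([0,T];H^1)$ and satisfies the energy identity from $t=0$.*

*(b) If $\theta_0$ is quasisymmetric, the tame solution is unique. For fixed $\alpha,\gamma,M$, it depends continuously on such data in the uniform norm.*

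*(c) There is a $C^\infty$ circle map $\theta_0$, with $\theta_0'>0$ off $2\pi\mathbb Z$, such that for every $Y_0$ as above the datum $Y_0\circ\theta_0$ has a continuum of tame solutions. All of them are uniformly Lipschitz in $s$, lie in $C([0,T];H^1)$, and satisfy the energy identity from $t=0$.*

Thus the hypothesis $|X_0|_*>0$ of [MRS] is not needed for existence. For uniqueness it can be greatly weakened, but it cannot be dropped, even for a smooth injective parametrization of the unit circle.

For bi-Lipschitz parametrizations the shape may also be critical. Given a smooth $E:\mathbb T\to\mathbb C\setminus\{0\}$, let $\mathcal D(E,k,\varepsilon)$ be the set of injective maps $Y\circ\theta$, with $Y$ Lipschitz and $\theta$ a Lipschitz circle map, such that
$$1/k\le\theta'\le k,\qquad |Y_x/E-1|\le\varepsilon\quad\text{a.e.}$$

**Theorem 2.** *For every $k\ge1$ there are $0<\varepsilon_k<\varepsilon_k'$ with the following property. For every $E$, each $X_0\in\mathcal D(E,k,\varepsilon_k)$ is the datum of exactly one local solution that stays in $\mathcal D(E,k,\varepsilon_k')$ for small $t$.*

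This covers every bi-Lipschitz parametrization of every $C^1$ Jordan curve. It also allows corners that are small in terms of $k$. The case $k=1$ corresponds to the known results for small Lipschitz perturbations of smooth data.

**Corollary 3.** *(a) If a regular solution has a finite maximal time $T_*$, then $\|\Gamma(t)\|_\gamma\to\infty$ as $t\to T_*$, for every $\gamma\in(0,1)$. If $T_*=\infty$ and $\limsup_{t\to\infty}\|\Gamma(t)\|_\gamma<\infty$ for some $\gamma$, the solution converges exponentially to a uniformly parametrized circle.*

*(b) If $\Phi_*(Y_0(\mathbb T))<\pi/4$, the solutions constructed in Theorem 1 are global and converge exponentially to uniformly parametrized circles.*

Part (a) removes the parametrization from the criteria of [MRS]. Part (b) answers the question of [TW] mentioned above.

We treat only the Hookean law, and we do not settle global regularity for arbitrary shapes. The Besov class of [CN] also contains some rough shapes that our theorems do not cover.

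### Method and quoted facts

We write $X=Y\circ\theta$, where $\theta$ solves Tong's tangential Peskin problem [T]. The proofs rest on two observations. First, the tangential problem is solved exactly by conformal welding. Second, the linearized equation for $Y$ is solved by the Loewner flow of the same welding. The Schwarz–Pick lemma then gives estimates for $Y$ that need no pointwise bound on the stretching.

We use the following facts from [MRS, Theorems 1.3, 1.4, 1.6, 1.8, Corollary 1.5, Lemma 5.6], in the arXiv numbering.

- **(M1)** Well-stretched $h^{1,\gamma}$ data have a unique maximal solution in $C([0,T_*);C^{1,\gamma})$. It is regular for $t>0$ and satisfies the energy identity, so $\int|X_s|^2$ is nonincreasing.
- **(M2)** If $\|X_s\|_{C^\gamma}/|X|_*$ stays bounded, then $T_*=\infty$ and $X$ converges exponentially, in every $C^n$, to a uniformly parametrized circle. The same conclusion holds for data $C^{1,\gamma}$-close to such a circle.
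- **(M3)** Bounds for $\|X\|_{C^{1,\gamma}}$ and $1/|X|_*$ on $[t-\tau,t]$ give bounds, depending on $\tau$, for every $\|X(t)\|_{C^n}$.

Classical facts on conformal and quasiconformal maps can be found in [Po, AIM].

## 2. The tangential problem and conformal welding

Put $\kappa(h)=\frac12\cot\frac h2$. For a smooth family of circle diffeomorphisms $\theta(\cdot,t)$, define $f>0$ by $f(\theta(s,t),t)=\theta_s(s,t)$. Let $\langle f\rangle$ be the mean of $f$ over $\mathbb T$. For $z=x+iy$ with $y>0$, put
$$w(z,t)=\frac1\pi\int_{\mathbb T}f(\xi,t)\,\kappa(\xi-z)\,d\xi .$$
Then $w$ is holomorphic, periodic and smooth up to $\mathbb R$. Also $\operatorname{Im}w=f$ on $\mathbb R$ and $w(i\infty)=i\langle f\rangle$. The Poisson formula and the Schwarz–Pick lemma give
$$\frac{\operatorname{Im}w}{y}=\frac1\pi\int_{\mathbb R}\frac{f(\xi)\,d\xi}{|z-\xi|^2},\qquad |w'|\le\frac{\operatorname{Im}w}{y}. \tag{1}$$
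The tangential Peskin problem is
$$\theta_t=\operatorname{Re}w(\theta,t),\qquad\text{equivalently}\qquad \theta_t+i\theta_s=w(\theta,t). \tag{T}$$

Let $\mathcal G$ be the set of univalent maps $G:\{|z|>1\}\to\mathbb C\setminus\{0\}$ with $|G(z)/z|\to1$ at infinity. By Koebe's theorems, $\mathcal G$ is compact under locally uniform convergence, and $|G(z)|\le4|z|$.

For $G\in\mathcal G$ and $t>0$, let $\Omega_t\ni0$ be the interior of the curve $G(\{|z|=e^t\})$. Let $F_t:\mathbb D\to\Omega_t$ be the Riemann map with $F_t(0)=0$ and $F_t'(0)>0$. Define $\theta^G$, modulo $2\pi$, by
$$F_t\big(e^{i\theta^G(s,t)}\big)=G(e^{t+is}). \tag{2}$$

Let $\mathcal G_{\rm an}$ consist of those $G$ that extend across the unit circle, remaining univalent and zero-free. For such $G$, (2) also makes sense near $t=0$. Every analytic circle diffeomorphism $\vartheta$ equals $\theta^G(\cdot,0)$ for some $G\in\mathcal G_{\rm an}$. To see this, glue the two sides of the circle by $\vartheta$, uniformize the resulting sphere, and normalize. We call $G$ the *welding* of $\vartheta$.

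**Lemma 4.** *The function $\theta^G$ is a smooth solution of (T), and $\langle f\rangle=\frac d{dt}\log F_t'(0)$. The map $G\mapsto\theta^G$ is continuous into $C^\infty_{\rm loc}(\mathbb R\times(0,\infty))$, modulo $2\pi$. Moreover $\max\theta^G_s$ is nonincreasing in $t$, and $\min\theta^G_s$ is nondecreasing.*

*Proof.* Smoothness and continuity follow from the classical smooth dependence of the Riemann map on a smooth boundary curve $Z$. We recall the reason. Let $\mathcal A$ be the boundary values of holomorphic functions in $\mathbb D$ that are real at $0$. The correspondence $\psi=\theta^{-1}$ solves $Z\circ\psi\in e^{ix}\mathcal A$. The derivative of this equation in $\psi$ is $\dot\psi\mapsto ie^{ix}F'\dot\psi/\psi'$ modulo $e^{ix}\mathcal A$. It is an isomorphism in each $C^{n,1/2}$, because $F'\mathcal A=\mathcal A$ and the purely imaginary functions form a complement of $\mathcal A$. So the implicit function theorem applies.

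The operator $\partial_t+i\partial_s$ annihilates the right side of (2). Hence
$$\theta_t+i\theta_s=\frac{i\,\partial_tF_t(\zeta)}{\zeta F_t'(\zeta)},\qquad \zeta=e^{i\theta}.$$
The right side is holomorphic for $\zeta\in\mathbb D$. Its imaginary part on the circle is $f$, and its value at $0$ is the imaginary number $i\frac d{dt}\log F_t'(0)$. It therefore equals $w$.

Finally, $\partial_t\log\theta_s=(\partial_y\operatorname{Im}w)(\theta)$. This is nonpositive at a maximum of $f$ and nonnegative at a minimum. ∎

We need a trace inequality. Let $\Lambda$ be holomorphic near the strip $0\le\operatorname{Im}\zeta\le r$, where $r\le1$, with $\Lambda'$ periodic. Let $D$ be the integral of $|\Lambda'|^2$ over one period of the strip. If $\vartheta$ is a circle map with $[\vartheta]_\alpha\le M$, then
$$\int_{\mathbb T}|\Lambda(s+ir)-\Lambda(s)|\,d\vartheta(s)\le C(\alpha,M)\,r^{\alpha/2}D^{1/2}. \tag{3}$$
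Indeed, the mean value inequality on discs of radius $\rho=\min(y,r-y)$ gives $\int|\Lambda'(s+iy)|^2d\vartheta\le C\rho^{\alpha-2}D$. Apply Cauchy–Schwarz and integrate in $y$.

**Lemma 5.** *Let $G\in\mathcal G_{\rm an}$, $\theta=\theta^G$ and $\vartheta=\theta(\cdot,0)$, with $[\vartheta]_\alpha\le M$. There is $C=C(\alpha,M)$ such that, for $0<t\le1$,*
$$a(t):=\int_0^t\langle f\rangle\le Ct^\alpha,\qquad \|\theta(t)-\vartheta\|_\infty\le Ct^{\alpha/4},\qquad [\theta(t)]_{\alpha/8}\le C. \tag{4}$$

*Proof.* Define $\Lambda$ on $0\le\operatorname{Im}\zeta\le t$ and $\varphi$ on $\operatorname{Im}z\ge0$ by
$$e^{i\Lambda(\zeta)}=F_t^{-1}\big(G(e^{t+i\zeta})\big),\qquad e^{i\varphi(z)}=F_t^{-1}\big(F_0(e^{iz})\big).$$
Choose the branches continuously in $t$. Then
$$\Lambda(s)=\theta(s,t),\qquad \Lambda(s+it)=\varphi(\vartheta(s)),\qquad \varphi(z)=z+ia+\sum_{n\ge1}c_ne^{inz},$$
where $a=a(t)$ by Lemma 4. Modulo $2\pi$, the map $\Lambda$ sends the strip univalently onto the region between $\mathbb R$ and $\varphi(\mathbb R)$. Hence
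$$0\le D=\int_{\mathbb T}\operatorname{Im}\varphi\;d\operatorname{Re}\varphi=2\pi a-\pi\sum n|c_n|^2 .$$
By (3),
$$2\pi a=\int\operatorname{Im}\varphi\,dx\le\int|\Lambda(s+it)-\Lambda(s)|\,d\vartheta\le Ct^{\alpha/2}a^{1/2}.$$
Thus $a\le Ct^\alpha$. Since $\sum|c_n|^2\le2a$, we also have $\int|\varphi(x)-x|\,dx\le Ct^{\alpha/2}$.

Together these estimates show that the increasing map $\theta(t)\circ\vartheta^{-1}$ is within $Ct^{\alpha/2}$ of the identity in $L^1$. By monotonicity it is within $Ct^{\alpha/4}$ uniformly.

Reflecting $\Lambda$ across $\mathbb R$ and using the mean value inequality gives $\theta_s\le CD^{1/2}/t\le C/t$. Use this bound when $|s-s'|\le t^2$, and the second bound in (4) when $|s-s'|\ge t^2$. This gives the third bound. ∎

**Lemma 6.** *Let $\vartheta_n$ be analytic circle diffeomorphisms with $\sup_n[\vartheta_n]_\alpha<\infty$, converging uniformly to a quasisymmetric map $\theta_0$. Then their weldings $G_n$ converge to a limit that depends only on $\theta_0$.*

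*Proof.* Let $F^n$ be the corresponding interior maps at time $0$. They are univalent and bounded by $4$. Take any subsequence along which $G_n\to G$ and $F^n\to F$. Both limits have finite Dirichlet integral near the unit circle.

We have $G_n(e^{is})=F^n(e^{i\vartheta_n(s)})$. Apply (3) to $G_n$ with the measure $d\vartheta_n$, and to $F^n$ with $dx$. In the limit,
$$\int\big|G(e^{r+is})-F(e^{-r+i\theta_0(s)})\big|\,d\theta_0(s)\le Cr^{\alpha/2}. \tag{5}$$

By the Beurling–Ahlfors theorem there is a quasiconformal self-map $\Xi$ of $\{|z|>1\}$, fixing $\infty$, with $\Xi(e^{i\theta_0(s)})=e^{is}$. Put $\Psi=F$ in $\mathbb D$ and $\Psi=G\circ\Xi$ outside. Each piece is in $W^{1,2}$ up to the circle, so its trace is its radial limit at almost every $e^{ix}$.

By Lindelöf's theorem, a radial limit of $G\circ\Xi$ at $e^{ix}$ is also the radial limit of $G$ at $e^{i\theta_0^{-1}(x)}$. By (5) and Fatou's lemma, the two traces therefore agree almost everywhere. Hence $\Psi\in W^{1,2}_{\rm loc}(\mathbb C)$, and $\Psi$ solves a Beltrami equation whose coefficient is determined by $\Xi$.

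Let $\Psi_0$ be a quasiconformal solution of that equation fixing $0$ and $\infty$. By Stoilow factorization, $\Psi\circ\Psi_0^{-1}$ is entire. It is injective near $\infty$ and vanishes at $0$, so $\Psi$ is a nonzero multiple of $\Psi_0$. The conditions $|G(z)/z|\to1$ and $F'(0)\ge0$ determine the multiple. ∎

## 3. The shape equation

Let $\theta$ be a smooth solution of (T), and let $X(s,t)=Y(\theta(s,t),t)$. Write $h=x-\xi$. For a function $W$, put
$$p_W=W_x(\xi),\qquad b_W=\frac{W(x)-W(\xi)}h-p_W .$$
Substituting $\xi=\theta(s')$ shows that (P) is equivalent to
$$Y_t(x)=\frac1\pi\int_{\mathbb T}f(\xi,t)\,K[Y](x,\xi)\,d\xi,\qquad K[Y]=\kappa(h)Y_x(x)-\frac{p_Y+R(p_Y,b_Y)}h , \tag{S}$$
where
$$R(p,b)=(p+b)\operatorname{Re}\frac{p^2}{(p+b)^2}-p .$$
The kernel $K[Y]$ is periodic in both variables. Note that
$$R(p,0)=0,\qquad D_bR(p,0)\,b=-(p/\bar p)\,\bar b. \tag{6}$$

### 3.1 The linear model

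Define
$$\mathcal Lv=\frac1\pi\int_{\mathbb T} f(\xi)\,Lv\,d\xi,\qquad Lv=\kappa(h)\big(v_x(x)-2\operatorname{Re}p_v\big)-\kappa'(h)\,\overline{\big(v(x)-v(\xi)\big)} .$$
With $\mathcal Cv=\frac1\pi\int f(\xi)\kappa(h)(v(x)-v(\xi))\,d\xi$, we have
$$\mathcal Lv=\mathcal L_1\operatorname{Re}v+i\mathcal L_2\operatorname{Im}v,\qquad \mathcal L_1=2\mathcal C\partial_x-\partial_x\mathcal C,\qquad\mathcal L_2=\partial_x\mathcal C .$$

A *test function* is a periodic function $Q$, holomorphic for $y>0$, smooth up to $\mathbb R$, and vanishing at $i\infty$. It satisfies $\mathrm{p.v.}\int\kappa(x-\xi)Q(x)\,dx=i\pi Q(\xi)$. Therefore $\int(\mathcal Cv)Q=-\int v\,wQ$, and
$$\int_{\mathbb T}(\mathcal L_1v)Q=\int_{\mathbb T}v\,(wQ'+2w'Q),\qquad\int_{\mathbb T}(\mathcal L_2v)Q=\int_{\mathbb T}v\,wQ'. \tag{7}$$

Fix $\beta\in(0,1)$ and put $\|v\|=\|v\|_{C^1}+[v_x]_\beta$. In this section, $c$ denotes constants depending only on $\beta$. For a real periodic function $g$, let $g_+(z)=\sum_{n>0}\hat g_ne^{inz}$ and $Bg(z)=y^{1-\beta}|g_+''(z)|$. We have
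$$g_+''(z)=\frac1{\pi i}\int_{\mathbb R}\frac{g(\xi)\,d\xi}{(\xi-z)^3}. \tag{8}$$
For complex $g$, put $Bg=B\operatorname{Re}g+B\operatorname{Im}g$. By the Hardy–Littlewood characterization of Hölder spaces, $\sup Bg$ is comparable to $[g_x]_\beta$.

Let $\iint$ denote integration over $\mathbb T\times(0,\infty)$. For real $g$, Parseval's formula gives
$$\Big|\int gQ\Big|=4\Big|\iint\overline{g_+''}\,Q\,y\Big|=4\Big|\iint\overline{g_+''}\,Q'y^2\Big| .$$
Set $(q,\sigma)=(Q,\beta)$ if $j=1$, and $(q,\sigma)=(Q',1+\beta)$ if $j=2$. In both cases,
$$\Big|\int gQ\Big|\le4\iint Bg\,|q|\,y^\sigma. \tag{9}$$

We say that $g$ is *$(\eta,A)$-bounded* at a given time if
$$Bg\le\eta\,\frac{\operatorname{Im}w}y+A\langle f\rangle\quad\text{everywhere},\qquad\|g\|_{L^1}\le A\langle f\rangle .$$

**Lemma 7.** *Let $v\in C^1([t_0,t];C^n)$ for all $n$. Suppose that $g=v_t-\mathcal Lv$ is $(\eta,A)$-bounded on $[t_0,t]$. Then*
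$$\|v(t)\|\le c\Big(\|v(t_0)\|+\eta+\big(A+\sup_{[t_0,t]}\|v\|\big)\int_{t_0}^t\langle f\rangle\Big).$$

The constant does not depend on $f$.

*Proof.* Since $|Lv|\le c|h|^{\beta-1}\|v\|$ for $|h|\le\pi$, we have
$$\|v_t\|_{L^1}\le(c\|v\|+A)\langle f\rangle. \tag{10}$$
It therefore suffices to bound $Bv(t)$. We may assume that $v$ is real and $v_t=\mathcal L_jv+g$.

Let $\varphi_{\tau,t}$ be the flow of $\dot z=w$ from time $\tau$ to time $t$. Since $\operatorname{Im}w>0$, it maps the upper half-plane univalently into itself and increases $y$. Given a test function $Q^0$, put
$$Q(\tau)=(Q^0\circ\varphi_{\tau,t})(\varphi_{\tau,t}')^2\quad(j=1),\qquad Q(\tau)=Q^0\circ\varphi_{\tau,t}\quad(j=2).$$
These are test functions. Since $\partial_\tau\varphi_{\tau,t}+w\varphi_{\tau,t}'=0$, formula (7) gives
$$\frac d{d\tau}\int vQ=\int gQ,\qquad q_\tau+wq'+(3-j)w'q=0. \tag{11}$$

Viewed as a planar vector field, $w$ has divergence $2\operatorname{Re}w'$. Hence
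$$\partial_\tau|q|+\operatorname{div}(w|q|)=(j-1)(\operatorname{Re}w')\,|q| .$$
Put $I_r(\tau)=\iint|q(\tau)|\,y^r$. For $r>0$, integration by parts gives
$$I_r'=\iint|q|\,y^r\Big((j-1)\operatorname{Re}w'+r\,\frac{\operatorname{Im}w}y\Big). \tag{12}$$
Since $\sigma=\beta+j-1$, inequality (1) yields the key estimate
$$I_\sigma'\ge\beta\iint|q|\,y^\sigma\,\frac{\operatorname{Im}w}y\ge0. \tag{13}$$
Integrating (11) and using (9) and (13), we obtain
$$\Big|\int v(t)Q^0\Big|\le4\Big(\sup Bv(t_0)+\frac\eta\beta+A\int_{t_0}^t\langle f\rangle\Big)I_\sigma(t).$$

Now choose $Q^0(z)=\sum_{n\in\mathbb Z}(z-\bar z_0+2\pi n)^{-3}$. By (8), the left side equals $\pi|v_+''(z_0,t)|$. Unfolding the sum and rescaling gives $I_\sigma(t)\le c(\operatorname{Im}z_0)^{\beta-1}$. ∎

### 3.2 The remainder

Fix a smooth nowhere vanishing $E$, a number $M$, and $0<\varepsilon\le1/100$. Let $\mathcal N(E,\varepsilon,M)$ be the set of smooth $Y$ with $|Y_x/E-1|\le\varepsilon$ and $|Y|_*\ge1/M$. Below, $C$ and $\delta_0$ depend only on $\beta,\varepsilon,M$ and the $C^3$ norms of $E$ and $1/E$.

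**Lemma 8.** *Let $Y$ and $\tilde Y$ solve (S) with the same $f$, and lie in $\mathcal N(E,\varepsilon,M)$ at the time considered.*

*(i) If $v=Y/E$, then $v_t-\mathcal Lv$ is $(c\varepsilon\|v\|,\,C\|v\|)$-bounded.*

*(ii) Let $v=(Y-\tilde Y)/E$ and $0<\delta\le\delta_0$. Let $H$ bound the $\beta$-Hölder quotients of $Y_x/E$ and $\tilde Y_x/E$ over pairs of points at distance at most $3\delta$. Then $v_t-\mathcal Lv$ is $(\eta,A)$-bounded, with*
$$\eta=c\big(\varepsilon\|v\|+H\|(Ev)_x/E\|_\infty\big),\qquad A=C_\delta\big(\|v\|+H\|v\|_{C^1}\big).$$

*Proof.* We treat both cases together. In case (i), take $\delta=\delta_0$, delete all terms containing $\tilde Y$, and set $H=0$ in the formulas for $\eta$ and $A$. Put $W=Ev$. Then
$$v_t-\mathcal Lv=\frac1\pi\int f(\xi)\,\rho\,d\xi,\qquad \rho=\frac{K[Y]-K[\tilde Y]}{E(x)}-Lv .$$

Fix $\xi$. Multiplying $Y,\tilde Y,E$ by a common constant does not change $\rho$, so we may assume $E(\xi)=1$. For a function $r$ of $h$, define norms on $\{d/2\le|h|\le3d/2\}$ by
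$$|r|_d=\sup|r|+d\sup|r'|,\qquad\|r\|_d=|r|_d+d^{1+\beta}[r']_\beta .$$
For any function $Z$,
$$|b_Z|_d\le c\sup|Z_x-p_Z|,\qquad \|b_Z\|_d\le cd^\beta[Z_x]_\beta,$$
where the right sides are taken over $|h|\le3d/2$. If $U$ is a smooth matrix function with $U(0)=0$, and $|b|_d$ is bounded, the chain and product rules give
$$\|U(b)\,r\|_d\le c_U\big(|b|_d\|r\|_d+\|b\|_d|r|_d\big). \tag{14}$$

*Step 1: $d\le\delta$.* Write $O(\cdot)$ for a bound in $\|\cdot\|_d$ with constant $C$. We have
$$W_x=Ev_x+E_xv,\qquad p_W=p_v+(E_xv)(\xi),$$
$$b_W=Eb_v+(E-1)p_v+v(\xi)b_E=b_v+O(d\|v\|).$$
Also $\kappa(h)(E_xv)(x)-(E_xv)(\xi)/h=O(\|v\|)$, and $\kappa(h)-1/h$ is smooth. Hence
$$\frac1E\Big(\kappa(h)W_x-\frac{p_W-\overline{b_W}}h\Big)=\kappa(h)v_x-\frac{p_v-\overline{b_v}}h+O(\|v\|)=Lv+O(\|v\|).$$
Consequently
$$\rho=-\frac{\Delta}{hE}+O(\|v\|),\qquad \Delta=R(p_Y,b_Y)-R(p_{\tilde Y},b_{\tilde Y})+\overline{b_W}.$$

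Take $\delta_0$ so small that $|E-1|\le\varepsilon$ for $|h|\le2\delta_0$. Then both curves satisfy $|p-1|\le\varepsilon$, $|b|\le4\varepsilon$ and $|b|_d\le c\varepsilon$.

In case (i), (6) and (14) give $\|\Delta\|_d\le c\varepsilon\|b_W\|_d$.

In case (ii), let $(p_\lambda,b_\lambda)$ be the segment joining the two arguments of $R$. Then
$$\Delta=\int_0^1\Big[D_pR(p_\lambda,b_\lambda)\,p_W+\big(D_bR(p_\lambda,b_\lambda)-D_bR(1,0)\big)b_W\Big]d\lambda .$$
Here $D_pR(p,0)=0$ and $\|b_\lambda\|_d\le cHd^\beta+Cd$. So (14) gives
$$\|\Delta\|_d\le c\varepsilon\|b_W\|_d+(cHd^\beta+Cd)\|W_x/E\|_\infty .$$

In both cases, $\|\rho\|_d\le\eta d^{\beta-1}+C\|v\|$. We take $C\delta_0^{1-\beta}\le\varepsilon$, so that the last term is absorbed in the first.

*Step 2: $\delta/4\le d\le\pi$.* The terms $\kappa(h)v_x(x)$ cancel in $\rho$. For both curves $|p+b|\ge1/(3M)$, so we may cut $R$ off smoothly near $p+b=0$. The chain and product rules then give $\|\rho\|_d\le A$.

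Using a cutoff at scale $\delta$, we can now write $\rho$ as a sum of two terms. One is a function of norm at most $A$ in $C^{1,\beta}(\mathbb T)$, after enlarging $C_\delta$. The other is the periodization of a compactly supported function $\rho_1$ with $\|\rho_1\|_d\le c\eta d^{\beta-1}$ for all $d>0$.

*Step 3.* We claim that, for $z=x+iy$,
$$\Big|\int_{\mathbb R}\frac{\rho_1(h)\,dh}{(h-z)^3}\Big|\le c\,\eta\,\frac{y^{\beta-1}}{|z|^2}. \tag{15}$$
If $|x|\le y$, this follows from $|\rho_1|\le c\eta|h|^{\beta-1}$.

If $d=|x|>y$, subtract from $\rho_1$ its first-order Taylor polynomial at $x$. This does not change the integral. On $|h-x|\le d/2$ the difference is at most $c\eta d^{-2}|h-x|^{1+\beta}$, which contributes at most $c\eta d^{-2}y^{\beta-1}$. The remaining region contributes at most $c\eta d^{\beta-3}\le c\eta d^{-2}y^{\beta-1}$. This proves (15).

Sum (15) over periods, integrate against $f(\xi)\,d\xi$, and use (1) and (8). This gives the required bound on $B(v_t-\mathcal Lv)$. The $L^1$ bound follows from the same decomposition. ∎

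**Proposition 9.** *(a) Given $\gamma$ and $M$, there are $a_0,M'>0$ with the following property. Let $Y$ be a regular solution of (S) on $[t_0,t]$, with $Y(t_0)\in\mathcal Y(\gamma,M)$ and $a=\int_{t_0}^t\langle f\rangle\le a_0$. Then*
$$Y(t)\in\mathcal Y(\gamma,M'),\qquad\|Y(t)-Y(t_0)\|_{L^1}\le M'a .$$

*(b) Suppose $\int_0^T\langle f\rangle<\infty$. If two regular solutions of (S) on $(0,T]$ stay in some $\mathcal Y(\gamma,M)$ and have the same $L^1$ limit at $t=0$, they coincide for small $t$.*

*Proof.* (a) Take $\beta=\gamma$, and take $\varepsilon$ small in terms of $\gamma$. Translate so that $Y(t_0)$ has mean zero. Let $E$ be a mollification of $Y_x(t_0)$, at a scale depending only on $\gamma$ and $M$, such that $Y(t_0)\in\mathcal N(E,\varepsilon/2,M)$.

Put $v=Y/E$ and $S=\sup\|v\|$. As long as $Y\in\mathcal N(E,\varepsilon,2M)$, Lemmas 7 and 8(i) give
$$S\le c\|v(t_0)\|+c\varepsilon S+CaS. \tag{16}$$
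For small $\varepsilon$ and $a_0$, it follows that $S\le2c\|v(t_0)\|\le C$. By (10), $\|Y(t)-Y(t_0)\|_{L^1}\le Ca$. By interpolation, $\|Y(t)-Y(t_0)\|_{C^1}$ is as small as we wish if $a_0$ is small. So $Y$ cannot leave $\mathcal N(E,\varepsilon,2M)$.

(b) Take $\beta=\gamma/2$. By interpolation, both solutions converge in $C^{1,\beta}$ to the common limit. For small $t$ they therefore lie in one set $\mathcal N(E,\varepsilon,M)$, with $\varepsilon$ small in terms of $\beta$.

In Lemma 8(ii) we have $H\le C\delta^{\gamma-\beta}$. Choosing $\delta$ small gives $\eta\le c\varepsilon\|v\|$. So (16) holds for $v=(Y-\tilde Y)/E$, and $\|v(t)\|\le2c\|v(t_0)\|$ for $0<t_0<t$ with $t$ small. Let $t_0\to0$. ∎

## 4. Existence, uniqueness and global behavior

**Proposition 10.** *Let $Y_0\in\mathcal Y(\gamma,M)$. Let $\vartheta_n$ be analytic circle diffeomorphisms with $[\vartheta_n]_\alpha\le M$. Suppose that $\vartheta_n\to\theta_0$ uniformly and that their weldings $G_n$ converge to $G$. Then there is a tame solution $X=Y\circ\theta^G$ on $(0,T]$ with datum $Y_0\circ\theta_0$, and*
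$$Y(t)\in\mathcal Y(\gamma,C),\qquad\|Y(t)-Y_0\|_{L^1}\le Ct^\alpha. \tag{17}$$
*Moreover $\theta^G$ satisfies (4) with $\vartheta=\theta_0$. The constants $T$ and $C$ depend only on $\alpha,\gamma,M$.*

*Proof.* Choose smooth $Y_0^n\in\mathcal Y(\gamma,2M)$ converging to $Y_0$ in $C^1$. Let $X^n$ be the solution given by (M1) with datum $Y_0^n\circ\vartheta_n$. Then $Y^n=X^n\circ(\theta^{G_n})^{-1}$ solves (S), and $Y^n(t_0)\to Y_0^n$ in $C^{1,\gamma}$ as $t_0\to0$.

By Lemma 5 and Proposition 9(a), there is $T=T(\alpha,\gamma,M)$ such that $Y^n$ satisfies (17), with $Y^n_0$ in place of $Y_0$, for as long as it exists in $[0,T]$. Since $\theta^{G_n}$ is a smooth family of diffeomorphisms on $[0,T]$, (M2) shows that $X^n$ exists on all of $[0,T]$.

By Lemma 4, $\theta^{G_n}\to\theta^G$ smoothly on each interval $[\tau,T]$. So $\|X^n\|_{C^{1,\gamma}}$ and $1/|X^n|_*$ are bounded there, uniformly in $n$. By (M3) and the equation, a subsequence converges to a regular solution $X=Y\circ\theta^G$ on $(0,T]$.

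The bounds (4) and (17) pass to the limit. They show that $X$ is tame, that $Y(t)\to Y_0$ in $C^1$, and that $X(t)\to Y_0\circ\theta_0$ uniformly. ∎

**Proof of Theorem 1(a).** Let $\vartheta_n-s$ be the Poisson mollification of $\theta_0-s$ at scale $1/n$. Then $\vartheta_n$ is an analytic diffeomorphism with $[\vartheta_n]_\alpha\le M$. Since $\mathcal G$ is compact, Proposition 10 applies along a subsequence.

If $X_0\in H^1$, then $Y_0^n\circ\vartheta_n\to X_0$ in $H^1$. By (M1), $\|X_s(t)\|_{L^2}\le\|\partial_sX_0\|_{L^2}$. Together with uniform convergence, this gives $X(t)\to X_0$ in $H^1$. The energy identity on $[\tau,t]$ then extends to $\tau=0$. ∎

**Proof of Theorem 1(b).** Composition with a $C^1$ diffeomorphism preserves quasisymmetry. So we may assume that $Y_0$ has constant speed and $\theta_0(0)=0$.

Let $X$ be any tame solution with datum $X_0$, with exponents $\alpha',\beta$. Let $\tau_n\to0$. Write $X(\tau_n)=Y_n\circ\vartheta_n$, where $Y_n$ has constant speed and $\vartheta_n(0)=0$. By tameness, the $Y_n$ lie in a fixed set $\mathcal Y(\beta,M_1)$, and the $\vartheta_n$ are uniformly $\alpha'$-Hölder. Any limit point is a normalized constant-speed factorization of $X_0$. Hence $Y_n\to Y_0$ and $\vartheta_n\to\theta_0$ uniformly.

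Since $X(\tau_n)$ is smooth, these properties persist, with a larger $M_1$, if we replace $\vartheta_n$ by a sufficiently fine Poisson mollification and $Y_n$ by $X(\tau_n)\circ\vartheta_n^{-1}$. So we may assume that $\vartheta_n$ is analytic. By Lemma 6, its welding $G_n$ converges to a map $G$ determined by $\theta_0$.

Apply Lemma 5 and Proposition 9(a) to $X(t)\circ\theta^{G_n}(\cdot,t-\tau_n)^{-1}$, and let $n\to\infty$. We find that $Y=X\circ(\theta^G)^{-1}$ stays in some $\mathcal Y(\beta,M_2)$ for small $t$ and tends to $Y_0$ in $L^1$.

This $Y$ solves (S) with the coefficient $f$ of $\theta^G$. That coefficient does not depend on $X$, and $\int_0^1\langle f\rangle<\infty$ by (4). Proposition 9(b) gives uniqueness for small $t$, and (M1) gives it afterwards.

For continuous dependence, take a convergent sequence of such data. The solutions satisfy (4) and (17) uniformly. By the compactness argument of Proposition 10, every subsequence has a further subsequence converging uniformly on $\mathbb T\times[0,T]$ to a tame solution with the limiting datum. That solution is unique. ∎

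**Proof of Corollary 3.** (a) Fix a time $t_0$ at which $X$ is regular. The energy bounds $[X(t)]_{1/2}$ for $t\ge t_0$. If also $\|\Gamma(t)\|_\gamma\le M$, then Theorem 1(a),(b) continues $X$ to time $t+T$, with $T$ independent of $t$. This proves the first assertion.

Moreover, $X(t+T)=Y\circ\theta^G(\cdot,T)$ with $Y\in\mathcal Y(\gamma,C)$ and $G$ in the compact set $\mathcal G$. So $\|X_s\|_{C^\gamma}/|X|_*$ is bounded at time $t+T$, independently of $t$. The second assertion follows from (M2).

(b) Since $Y(t)\to Y_0$ in $C^1$ and $|Y_0|_*>0$, we have $\Phi_*(\Gamma(t))<\pi/4$ for small $t>0$. From such a time, [TW, Theorem 1.1] gives a global solution converging in $H^2$ to an equilibrium. Now apply (M2). ∎

## 5. Non-uniqueness: proof of Theorem 1(c)

The idea is that gluing at different rates on the two sides of a point can open that point into a hole. Examples of this kind are classical in welding theory; see Oikawa [O].

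Define $\theta_0:(0,2\pi)\to(0,2\pi)$ by
$$\cot\frac{\theta_0(s)}2=\exp\frac1s-\exp\frac1{(2\pi-s)^2},$$
and extend it to a circle map. It is $C^\infty$, and off $2\pi\mathbb Z$ it is analytic with positive derivative. As $r\downarrow0$,
$$\theta_0(r)\sim2e^{-1/r},\qquad\theta_0(-r)\sim-2e^{-1/r^2}.$$

Glue $\mathbb D^*=\{|z|>1\}\cup\{\infty\}$ to $\mathbb D$ by identifying $e^{is}\in\partial\mathbb D^*$ with $e^{i\theta_0(s)}\in\partial\mathbb D$ for $0<s<2\pi$. The result is a Riemann surface $\mathcal R$, homeomorphic to a sphere minus a point. Near its end, $\mathcal R$ consists of an upper half-neighborhood of $z=0$ and a lower half-neighborhood of $\zeta=0$. They are glued by $z=\theta_0(\zeta)$ for real $\zeta\ne0$.

**Step 1: $\mathcal R$ is hyperbolic.** For small $r>0$, put
$$\ell(r)=\log\log\log\frac1r,\qquad \ell_+(r)=\ell(\theta_0(r)),\qquad\ell_-(r)=\ell(|\theta_0(-r)|)-\log2 .$$
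Then $\ell_+-\ell_-=O(r)$ and $|\ell_\pm'|\le C/(r\log\frac1r)$.

Near the end, define a 1-form as follows. On the upper half it is $d\ell(|z|)$. On the lower half, where $\zeta=re^{-i\phi}$ with $0\le\phi\le\pi$, it is
$$d\big[(1-\phi/\pi)\,\ell_+(r)+(\phi/\pi)\,\ell_-(r)\big].$$
This form is locally the differential of a Lipschitz function. It is square integrable, and its period around the end is $\pm\log2$.

No such form exists on a punctured disc. Indeed, Cauchy–Schwarz on circles would bound its squared norm below by $(\log2)^2\int_0 dr/(2\pi r)=\infty$. So $\mathcal R$ is not conformally $\mathbb C$. By uniformization there is a conformal bijection $Z:\mathcal R\to\mathbb D^*$ with $Z(\infty)=\infty$. Put $\mathfrak g=\log|Z|>0$.

**Step 2: a lower bound for $\mathfrak g$.** We claim that
$$\frac{\mathfrak g(z)}{1-|z|}\to\infty\qquad\text{as }z\to1\text{ in }\mathbb D. \tag{18}$$
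On $\mathbb D^*$, the maximum principle gives $\mathfrak g\ge\log|z|$. For small $s>0$, the map $\theta_0$ is holomorphic with $\operatorname{Re}\theta_0'>0$ on the disc $|\zeta-s|<s^2/10$. This disc is therefore a chart of $\mathcal R$, and Harnack's inequality gives $\mathfrak g\ge s^2/C$ at its center.

On $\mathbb D$, the positive harmonic function $\mathfrak g$ dominates the Poisson integral of its boundary values. By Fatou's lemma, the lower limit in (18) is at least $C^{-1}\int_0s^2\theta_0^{-2}\,d\theta_0=\infty$.

**Step 3: a family of tangential solutions.** For $0\le\lambda<1$, the function $Z+\lambda/Z$ embeds $\mathcal R$ in the sphere. Compose it with an affine map so that its restrictions $F$ to $\mathbb D$ and $G=G^\lambda$ to $\mathbb D^*$ satisfy $F(0)=0$, $F'(0)>0$ and $G\in\mathcal G$. The complement $\mathcal K$ of the image is a filled ellipse.

Let $k=\max\theta_0'$, and define
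$$V=k\log|G^{-1}|\ \text{ on }G(\mathbb D^*),\qquad V=\log|F^{-1}|\ \text{ on }F(\mathbb D),\qquad V=0\ \text{ elsewhere}.$$
Across the analytic seam, the normal derivative of $V$ jumps by $(k-\theta_0')/|G'|\ge0$. So $V$ is subharmonic in $\mathbb C\setminus\mathcal K$.

Transfer $\mathfrak g$ to the image and extend it by zero on $\mathcal K$. By (18), for each $\epsilon>0$ the function $V+\epsilon\mathfrak g$ is continuous and nonnegative near $\mathcal K$, and it vanishes on $\mathcal K$. It is therefore subharmonic in $\mathbb C$. Letting $\epsilon\to0$ shows that $V$ is subharmonic in $\mathbb C$.

The logarithmic singularities of $V$ and $\log|F_t^{-1}|$ at $0$ cancel in their difference. So the maximum principle gives
$$V-kt\le\log|F_t^{-1}|\qquad\text{in }\Omega_t. \tag{19}$$
Comparing normal derivatives on $\partial\Omega_t$ gives $\theta^G_s\le k$. Evaluating at $0$ gives $F_t'(0)\le e^{kt}F'(0)$. By the Schwarz lemma, $F_t^{-1}\circ F\to\mathrm{id}$ locally uniformly as $t\to0$.

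Fix $s_0\in(0,2\pi)$. Near $s_0$, the function $G(e^{i\zeta})$ continues across $\mathbb R$ as $F(e^{i\theta_0(\zeta)})$. Consider the functions $F_t^{-1}(G(e^{t+i\zeta}))$ on a fixed small upper half-disc centered at $s_0$. They are bounded by $1$, unimodular on the diameter, and bounded away from zero by (19). By reflection they form a normal family on the whole disc.

In the open half-disc they converge to $e^{i\theta_0(\zeta)}$. Hence $\theta^G(t)\to\theta_0$ in $C^1_{\rm loc}(0,2\pi)$. Since $0<\theta^G_s\le k$, the convergence is also uniform and in $H^1$.

**Step 4: distinct solutions of (P).** Apply Proposition 10 with $G_n(z)=e^{-1/n}G(e^{1/n}z)$, for which $\vartheta_n=\theta^G(\cdot,1/n)$. We obtain tame solutions $X^\lambda=Y^\lambda\circ\theta^{G^\lambda}$ on a common time interval. They are uniformly Lipschitz in $s$ and converge to $Y_0\circ\theta_0$ in $H^1$. So they satisfy the energy identity from $t=0$.

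Suppose $X^\lambda(t)=X^\mu(t)$ along a sequence $t\to0$. Then $\theta^{G^\mu}(t)=\chi_t\circ\theta^{G^\lambda}(t)$, where $\chi_t=Y^\mu(t)^{-1}\circ Y^\lambda(t)$ tends to the identity in $C^1$. Extend $\chi_t$ to $\mathbb D$ by $re^{ix}\mapsto re^{i\chi_t(x)}$.

Consider the map equal to $G^\mu\circ(G^\lambda)^{-1}$ outside $\Omega_t^\lambda$ and to $F_t^\mu\circ\chi_t\circ(F_t^\lambda)^{-1}$ inside. By (2), it is a homeomorphism of $\mathbb C$. It is quasiconformal with dilatation tending to $1$, and near $\infty$ it is independent of $t$. Passing to the limit shows that $G^\mu\circ(G^\lambda)^{-1}$ is affine. Then $Z+\mu/Z$ is an affine function of $Z+\lambda/Z$, which forces $\lambda=\mu$. ∎

## 6. Critical shapes: proof of Theorem 2

We use time-weighted Hölder norms, as is standard in critical problems (compare [CHN]). In Lemma 11 and Proposition 12 we assume
$$k\ge2,\qquad 1/k\le f\le k,\qquad\beta=1-k^{-2},\qquad T\le1 .$$
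Constants $c$ now depend only on $k$. We have $1/k\le\operatorname{Im}w\le k$. The Schwarz–Pick lemma, applied to $w-i/k$, gives
$$y|w'|\le\operatorname{Im}w-1/k. \tag{20}$$

**Lemma 11.** *Let $v\in C^1((0,T];C^n)$ for all $n$, with $v_x$ bounded and $v(\tau)\to v_0$ uniformly as $\tau\to0$. Suppose that $g=v_t-\mathcal Lv$ is $(\eta\tau^{-\beta},A\tau^{-\beta})$-bounded at each time $\tau$. Then*
$$\|v_x(t)\|_\infty+t^\beta[v_x(t)]_\beta\le cD,\qquad D=\|\partial_xv_0\|_\infty+\eta+At^{1-\beta}.$$

*Proof.* As in Lemma 7, we may take $v$ real with $v_t=\mathcal L_jv+g$. We keep the notation of that proof, and put $J=t^{-\beta}I_\sigma(t)$.

*Step 1.* We claim that
$$\int_0^t\tau^{-\beta}I_{\sigma-1}\,d\tau\le cJ,\qquad \sup_{\tau\le t/2}I_{\sigma-\beta}(\tau)\le cJ,\qquad\lim_{r,\tau\to0}\iint_{y<r}|q(\tau)|\,y^{\sigma-\beta}=0. \tag{21}$$
By (13), $\int_0^tI_{\sigma-1}\le cI_\sigma(t)$. This handles the part $\tau\ge t/2$ of the first integral. From now on let $\tau\le t/2$.

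Suppose $j=2$, so that $\sigma-1=\beta$. By (20),
$$y\operatorname{Re}w'+\beta\operatorname{Im}w\ge1/k-(1-\beta)k=0 .$$
So $I_\beta$ is nondecreasing by (12), and therefore $I_\beta(\tau)\le cI_\sigma(t)/t$. The three claims follow, using $I_1\le I_\beta^\beta I_{1+\beta}^{1-\beta}$ and $\iint_{y<r}|q|\,y\le r^{1-\beta}I_\beta$.

Suppose $j=1$. Then the measure $|Q|\,dx\,dy$ is transported by $w$, and mass enters through the real axis. Put $m(\tau)=\int_{\mathbb T}|Q(x,\tau)|\,dx$. This dominates $\int_{\mathbb T}|Q(x+iy,\tau)|\,dx$ for every $y>0$. We have
$$I_0'=\int_{\mathbb T}f|Q|\,dx\ge m/k .$$
Since $\operatorname{Im}\varphi_{t/2,t}\ge t/(2k)$, a change of variables gives $I_0(t/2)\le cJ$. This proves the second claim, and also $\int_0^{t/2}m\le cJ$.

Next put $\mu(\tau)=\iint_{y<2k\tau}|Q(\tau)|$ and $\nu=1/(2k^2)$. The upper edge of this region moves faster than the flow, so
$$\mu'\ge m/k\ge\nu\mu/\tau .$$
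Hence $\mu(r)\le cJ(r/t)^\nu$ for $r\le t/2$. For $\tau\le r\le t/2$, the flow from time $\tau$ to time $r$ maps $\{y<kr\}$ into $\{y<2kr\}$. Consequently
$$\iint_{y<kr}|Q(\tau)|\le cJ(r/t)^\nu\qquad\text{for all }r\ge\tau,$$
where for $r>t/2$ we use the second claim. This proves the third claim. Since $\nu<1-\beta$, summing over dyadic $r\ge\tau$ gives
$$I_{\beta-1}(\tau)\le c\tau^\beta m(\tau)+cJ\tau^{\beta-1}(\tau/t)^\nu .$$
This proves the first claim.

*Step 2: the Hölder bound.* By (8), we have $y|v_+''|\le c\|v_x\|_\infty$, the same bound for $v_0$, and $y^2|(v-v_0)_+''|\le c\|v-v_0\|_\infty$. With (9) and the last two claims in (21), this gives
$$\limsup_{\tau\to0}\Big|\int v(\tau)Q(\tau)\Big|\le c\|\partial_xv_0\|_\infty J .$$
Integrating (11) and using the first claim, we get $|\int v(t)Q^0|\le cDJ$. The choice of $Q^0$ made in Lemma 7 now gives $t^\beta[v_x(t)]_\beta\le cD$. The same bound holds at all earlier times.

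*Step 3: the sup bound.* Fix $x_0$. Let $x(\tau)$ solve $\dot x=\operatorname{Re}w(x+it,\tau)$ with $x(t)=x_0$. Put
$$z_\tau=x(\tau)+it,\qquad P(z,\tau)=\sum_{n\in\mathbb Z}(z-\bar z_\tau+2\pi n)^{-2}.$$
Then $-\frac1\pi\operatorname{Im}\int vP$ is the Poisson integral of $v_x$ at $z_\tau$. By (7),
$$\frac d{d\tau}\int vP=\int v\tilde P+\int gP,\qquad\tilde P=(w-\dot x)P'+(4-2j)\,w'P .$$

Since $|w'|\le k/y$, we have $|w(z)-\dot x|\le k+k\,d_{\rm hyp}(z,z_\tau)$, where $d_{\rm hyp}$ is hyperbolic distance in the half-plane. Unfolding the sums and rescaling gives
$$\iint|\tilde P|\,y^\beta+\iint|P|\,y^{\beta-1}\le ct^{\beta-1}.$$
Also $\iint|P|\,y^\beta\le c$, because $P$ decays exponentially in $y$. By (9) and Step 2,
$$\Big|\frac d{d\tau}\int vP\Big|\le c\tau^{-\beta}\big(t^{\beta-1}D+A\big).$$

Integrating over $(0,t)$ shows that the Poisson integral of $v_x(t)$ at $x_0+it$ has modulus at most $cD$. It differs from $v_x(x_0,t)$ by at most $ct^\beta[v_x(t)]_\beta$. ∎

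**Proposition 12.** *There are $c_1\ge1$ and $\varepsilon_*>0$, depending only on $k$, with the following properties. Let $0<\varepsilon\le\varepsilon_*$, and let $E$ and $M$ be given.*

*(a) There are $T,C>0$ such that the following holds. Let $Y$ solve (S), be regular for $t>0$, and be continuous in $C^{1,\beta}$ at $t=0$, with $Y(0)\in\mathcal N(E,\varepsilon,M)$. Then, for as long as $Y$ exists in $(0,T]$,*
$$Y(t)\in\mathcal N(E,c_1\varepsilon,2M),\qquad t^\beta[Y_x/E]_\beta\le c_1\varepsilon,\qquad\|Y(t)-Y(0)\|_{L^1}\le Ct^{1-\beta}. \tag{22}$$

*(b) If two regular solutions of (S) on $(0,T]$ satisfy (22) with the same Lipschitz initial value, they coincide for small $t$.*

*Proof.* (a) Translate so that $Y(0)$ has mean zero, and put $v=Y/E$. Let $Y^\flat$ be a mollification of $Y(0)$, and put $v^\flat=Y^\flat/E$ and $u=v-v^\flat$. We choose the scale of mollification, depending only on $E$ and $\varepsilon$, so that $\|u_x(0)\|_\infty\le4\varepsilon$. The kernel $Lv^\flat$ is smooth, so $\mathcal Lv^\flat$ is $(0,C)$-bounded.

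Work on an interval on which $Y\in\mathcal N(E,c_1\varepsilon,2M)$ and $\|Y-Y(0)\|_\infty\le1$. Put
$$S=\sup_\tau\big(\|u_x\|_\infty+\tau^\beta[u_x]_\beta\big).$$
Then $\|v(\tau)\|\le S\tau^{-\beta}+C$. Lemma 8(i), and Lemma 11 applied to $u$, give
$$S\le c\varepsilon+cc_1\varepsilon(S+CT^\beta)+C(S+1)T^{1-\beta}.$$
If $c_1\varepsilon$ is small in terms of $k$, and then $T$ is small, this gives $S\le c_2\varepsilon$ with $c_2$ independent of $c_1$.

By (10), $\|Y(t)-Y(0)\|_{L^1}\le Ct^{1-\beta}$. Since $Y$ is uniformly Lipschitz, $\|Y(t)-Y(0)\|_\infty$ is small when $T$ is small. Using $Y_x/E=v_x+vE_x/E$, we obtain for small $T$
$$|Y_x/E-1|\le(c_2+6)\varepsilon,\qquad t^\beta[Y_x/E]_\beta\le(c_2+1)\varepsilon .$$

Finally, each chord of $Y(t)$ is at least $3/4$ as long as the corresponding chord of $Y(0)$. On short arcs, where $E$ is nearly constant, this follows from the bound on $Y_x/E$. For the other pairs of points it follows from uniform closeness. Taking $c_1=c_2+7$ closes the continuity argument.

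(b) Put $v=(Y-\tilde Y)/E$ and
$$S=\sup_{\tau\le T'}\big(\|v_x\|_\infty+\tau^\beta[v_x]_\beta\big)<\infty .$$
Apply Lemma 8(ii) with $\delta=\delta_0$ and $H=c_1\varepsilon\tau^{-\beta}$. By (10),
$$\sup\|v\|_{L^1}\le C(T')^{1-\beta}\big(S+\sup\|v\|_\infty\big).$$
Interpolation then gives $\sup\|v\|_\infty\le o(1)\,S$ as $T'\to0$.

For small $T'$ we therefore have $\|(Ev)_x/E\|_\infty\le2S$, and $v_t-\mathcal Lv$ is $(c\varepsilon S\tau^{-\beta},CS\tau^{-\beta})$-bounded. Lemma 11 with $v_0=0$ gives
$$S\le\big(c\varepsilon+C(T')^{1-\beta}\big)S .$$
Hence $S=0$ if $\varepsilon_*$ and $T'$ are small. ∎

**Proof of Theorem 2.** Take $c_1$ and $\varepsilon_*$ from Proposition 12, with $2k^3$ in place of $k$. Let $\varepsilon_k'$ be a small absolute multiple of $\varepsilon_*$, and let $\varepsilon_k=\varepsilon_k'/(2c_1)$. Write $X_0=Y_0\circ\theta_0$ as in the definition of $\mathcal D(E,k,\varepsilon_k)$. Injectivity and the bound on $\partial_xY_0/E$ imply $|Y_0|_*>0$.

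*Existence.* Fine mollifications of $Y_0$ lie in $\mathcal N(E,2\varepsilon_k,M)$ for a fixed $M$. The Poisson mollifications of $\theta_0$ have derivative in $[1/k,k]$. By Lemma 4, the corresponding coefficients satisfy $1/k\le f\le k$ for all times.

Repeat the proof of Proposition 10, using Proposition 12(a) in place of Proposition 9(a). We obtain a solution with datum $X_0$ that stays in $\mathcal D(E,k,\varepsilon_k')$.

*Uniqueness.* Let $X$ be any such solution, and let $\tau_n\to0$. Write $X(\tau_n)=Z_n\circ\psi_n$ as in the definition of $\mathcal D(E,k,\varepsilon_k')$. Along a subsequence, $Z_n\to Z$ and $\psi_n\to\psi$ uniformly, and the limits satisfy the same bounds.

The map $\chi=\theta_0\circ\psi^{-1}$ is $k^2$-bi-Lipschitz, and $Z=Y_0\circ\chi$. Hence $(E\circ\chi)\chi'=E\,(1+O(\varepsilon_k'))$, with an absolute implied constant. The maps $\vartheta_n=\chi\circ\psi_n$ are therefore $k^3$-bi-Lipschitz, converge to $\theta_0$, and satisfy
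$$\vartheta_n'=\frac{X_s(\tau_n)}{E\circ\vartheta_n}\,\big(1+O(\varepsilon_k')\big).$$
The fraction is continuous. So all these properties persist when $\vartheta_n$ is replaced by a sufficiently fine Poisson mollification.

Now $X(\tau_n)\circ\vartheta_n^{-1}$ converges uniformly to $Y_0$, and for large $n$ it lies in a fixed set $\mathcal N(E,\varepsilon_*,M)$. By Lemma 6, the weldings $G_n$ of $\vartheta_n$ converge to a map $G$ determined by $\theta_0$.

Apply Proposition 12(a), starting at time $\tau_n$, to $X(t)\circ\theta^{G_n}(\cdot,t-\tau_n)^{-1}$, and let $n\to\infty$. It follows that $X\circ(\theta^G)^{-1}$ satisfies (22) with initial value $Y_0$. Proposition 12(b) and (M1) give uniqueness. ∎
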